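\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\UConf}{\mathrm{UConf}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sq}{\mathrm{Sq}}
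\newcommand{\pr}{\mathrm{pr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}

\title{Configuration spaces and simple homotopy equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homotopy type of configuration spaces is not invariant under simple homotopy equivalences. Precisely, in every even dimension $d\ge4$ we exhibit two simple homotopy equivalent closed manifolds whose configuration spaces of $k$ points, ordered or unordered, are not homotopy equivalent for any $k\ge2$. The manifolds are lens space bundles over a real projective space, and the invariant is a quadratic cohomology operation on a finite cover.

In the opposite direction, we prove that the ordered configuration space of two points is a homotopy invariant of simply connected closed manifolds of even dimension, extending a theorem of Levitt for 2-connected manifolds. Finally, we observe that some finite Poincar\'e complexes admit no Poincar\'e embedding of the diagonal.

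The common tool is the class of the diagonal, defined by Poincar\'e duality alone and taken together with its symmetries, as in Bianchi's graph field theories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Configuration spaces and homotopy invariance}
Let $M$ be a closed, connected, smooth manifold of dimension $d$. We write $\Conf_k(M)\subset M^k$ for the space of $k$-tuples of distinct points, and $\UConf_k(M)$ for its quotient by the symmetric group $\Sigma_k$.

A homotopy equivalence of closed manifolds does not induce a map of configuration spaces. Still, the loop space and the stable homotopy type of $\Conf_k(M)$ depend only on the homotopy type of $M$ \cite{Levitt,AouinaKlein}, and so does $\Conf_2(M)$ itself when $M$ is 2-connected \cite{Levitt}. Longoni and Salvatore \cite{LongoniSalvatore} showed that homotopy invariance fails in general, using the lens spaces $L(7,1)$ and $L(7,2)$. These manifolds are neither simple homotopy equivalent nor simply connected, which leaves two well-known questions; see for instance \cite{RaptisSalvatore}.
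\begin{enumerate}
\item Do simple homotopy equivalent closed manifolds have homotopy equivalent configuration spaces?
\item Do homotopy equivalent, simply connected closed manifolds have homotopy equivalent configuration spaces?
\end{enumerate}
A positive answer to (1) would imply one to (2), since the Whitehead group of the trivial group vanishes. There is also evidence for (1) from string topology. The string coproduct, which can be constructed from $\Conf_2(M)$, distinguishes $L(7,1)$ from $L(7,2)$ \cite{Naef}, but it is invariant under simple homotopy equivalences \cite{NaefSafronov,KenigsbergPorcelli}.

\subsection{Simple homotopy equivalences}
Our main result is a negative answer to question (1). We know of no earlier answer in either direction.

\begin{athm}\label{thm:A}
For every even $d\ge4$ there are closed, connected, oriented smooth $d$-manifolds $M,M'$ and a simple homotopy equivalence $M\to M'$ such that, for all $k\ge2$,
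\[
\Conf_k(M)\not\simeq\Conf_k(M')\qquad\text{and}\qquad\UConf_k(M)\not\simeq\UConf_k(M').
\]
\end{athm}

Both manifolds are quotients of $S^3\times S^{d-3}$ by a free action of the dihedral group of order $28$. For $d=4$ they are the mapping tori of complex conjugation on the lens spaces $L(14;1,1)$ and $L(14;3,5)$. They are constructed in Section \ref{sec:manifolds}, the invariant is computed in Section \ref{sec:seifert}, and the proof is completed in Section \ref{sec:distinguish}.

\subsection{Simply connected manifolds and Poincar\'e diagonals}
Our second result answers question (2) positively for two points in even dimensions.

\begin{athm}\label{thm:B}
Let $f\colon M'\to M$ be a homotopy equivalence of simply connected closed smooth manifolds of dimension $d\ge3$. Assume that $d$ is even, or that $2\cdot H_2(M;\Z)=0$. Then $f\times f$ lifts up to homotopy to a homotopy equivalence $\Conf_2(M')\to\Conf_2(M)$.
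\end{athm}

Theorem \ref{thm:B} is proved in Section \ref{sec:simplyconnected}. We do not settle question (2) for $k\ge3$, nor for $k=2$ in the remaining odd-dimensional cases.

One can also ask whether a Poincar\'e complex has anything playing the role of $\Conf_2$, that is, a Poincar\'e embedding of its diagonal. This problem is studied in \cite{KleinDiagonal,KleinNaef}. The operation behind Theorem \ref{thm:A} gives a short proof that the answer can be negative.

\begin{athm}\label{thm:C}
For every $d\equiv3\pmod4$ there is a finite Poincar\'e complex $X$ of dimension $d$ whose diagonal $X\to X\times X$ admits no Poincar\'e embedding.
\end{athm}

\subsection{The diagonal and its symmetries}
Our starting point is an idea of Bianchi \cite{Bianchi}. For a Poincar\'e duality space, he builds the class of the diagonal out of the equivalence $p_*\simeq p_!(-\otimes\omega)$ of functors on parametrised modules. No manifold structure enters, so the class is homotopy invariant, and coherently so. It is equivariant for the flip, and placing it on the edges of a graph gives an operation that is equivariant for the symmetries of the graph.

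We apply this idea to two graphs.
\begin{itemize}
\item \emph{An edge with its flip.} This gives a flip-equivariant stable map between the two-point configuration spaces of homotopy equivalent manifolds. In the simply connected case there is one obstruction to destabilising it. Equivariance forces the obstruction to be a norm, and Theorem \ref{thm:B} follows.
\item \emph{A bigon with the reflection exchanging its edges.} In a finite cover of $M\times M$, this amounts to the Evens norm of a lift of the diagonal class. The norm vanishes if the lifts of the diagonal are disjoint, which gives Theorem \ref{thm:C}. For a manifold there is then a secondary invariant, the norm of a chain bounding two lifts. This gives Theorem \ref{thm:A}.
\end{itemize}
We construct directly what we need for these two graphs, so the proofs do not depend on the theorems of \cite{Bianchi}.

\subsection{Related work}
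\begin{description}[style=unboxed,leftmargin=0cm]
\item[Lens spaces] The chains $A_j$ of Section \ref{sec:seifert}, and the method of intersecting them, come from \cite{LongoniSalvatore}; see also \cite{Miller,EvansLeeSaveliev}. Our new step is to twist by a reflection over a base of Euler characteristic zero. This kills the Whitehead torsion, while the norm still sees the intersections in the fibre.
\item[Simply connected manifolds] The rational homotopy type of $\Conf_2(M)$ is known to be a homotopy invariant for 2-connected $M$ \cite{LambrechtsStanley}, and for simply connected $M$ of even dimension \cite{CordovaBulens}. Real homotopy invariance holds for simply connected $M$ and all $k$ \cite{CamposWillwacher,Idrissi}. Theorem \ref{thm:B} is an integral statement. Its stable input, apart from the equivariance, is in the spirit of \cite{AouinaKlein,KleinWilliams}.
\item[Free actions on spheres] The proof of Theorem \ref{thm:C} is essentially the cohomological proof of Milnor's theorem that $\Sigma_3$ cannot act freely on a sphere \cite{Milnor}; see \cite[Chapter VII]{Bredon}. We only add the observation that it uses nothing beyond a Poincar\'e embedding of the diagonal.
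\end{description}

\section{Preliminaries}\label{sec:prelim}
Until Section \ref{sec:simplyconnected}, homology and cohomology have coefficients in $\F_2$.

\subsection{Duality and Gysin maps}
For a closed $n$-manifold $W$ and a compact subpolyhedron $D$, we use the duality isomorphisms
\[
H^i(W\setminus D)\cong H_{n-i}(W,D),\qquad H^i(W,W\setminus D)\cong H_{n-i}(D),
\]
under which the coboundary map corresponds to the boundary map.

A proper embedding of manifolds $i\colon Z\to Y$ has a Gysin map $i_!$, and $i_!(1)$ is the class dual to $Z$. The product of the classes dual to two transverse submanifolds is dual to their intersection. The square of $i_!(1)$ is $i_!$ of the top Stiefel--Whitney class of the normal bundle.

\subsection{The norm}
Let $\iota$ be a free involution of a manifold or CW complex $Y$. Let $\varrho\colon Y\to Y/\iota$ be the projection and $w\in H^1(Y/\iota)$ its characteristic class. A class $\nu\in H^n(Y)$ has an external square in $H^{2n}_{C_2}(Y\times Y)$ \cite[Chapter VII]{Steenrod}. Pulling it back along the equivariant map $y\mapsto(y,\iota y)$ gives the \emph{norm}
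\[
\Nm_\iota(\nu)\in H^{2n}(Y/\iota),
\]
the topological form of the Evens norm \cite{Evens}. The construction also applies with supports: if $\nu\in H^n(Y,Y\setminus Z)$ for a closed subset $Z$, then $\Nm_\iota(\nu)$ has support in $(Z\cap\iota Z)/\iota$. We use the following standard properties of the external square.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} $\Nm_\iota$ is natural for equivariant maps.
\item\label{N2} $\Nm_\iota(\nu\nu')=\Nm_\iota(\nu)\Nm_\iota(\nu')$ and $\varrho^*\Nm_\iota(\nu)=\nu\cdot\iota^*\nu$.
\item\label{N3} $\Nm_\iota(\nu+\nu')=\Nm_\iota(\nu)+\Nm_\iota(\nu')+\tr(\nu\cdot\iota^*\nu')$, where $\tr$ is the transfer of $\varrho$.
\item\label{N4} $\Nm_\iota(\varrho^*u)=\sum_l w^{n-l}\Sq^lu$ for $u$ of degree $n$, with or without supports.
\end{enumerate}

\begin{lem}\label{lem:gysin}
Let $Y$ be a manifold with a smooth free involution $\iota$, and let $i\colon Z\to Y$ be a properly embedded invariant submanifold of codimension $m$. Let $\xi$ be the normal bundle of $\bar\imath\colon Z/\iota\to Y/\iota$. Then for $a\in H^*(Z)$ we have
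\[
\Nm_\iota(i_!a)=\bar\imath_!\Big(\Nm_\iota(a)\cdot\sum_{l=0}^m w^{m-l}w_l(\xi)\Big).
\]
\end{lem}
\begin{proof}
Work in an invariant tubular neighbourhood, with supports in $Z$. There $i_!a$ is $a\cdot\varrho^*U$, where $U$ is the Thom class of $\xi$. Apply \ref{N2}, \ref{N4} and $\Sq^lU=w_l(\xi)U$.
\end{proof}

\subsection{Parametrised spectra}\label{subsec:param}
For a space $W$ let $\Sp^W=\Fun(W,\Sp)$, with unit $\bS$. A map $u$ of spaces induces adjoint functors $u_!\dashv u^*\dashv u_*$, and $p_W$ denotes the map $W\to*$.

If $W$ has the homotopy type of a finite complex, then $(p_W)_*$ preserves colimits and is equivalent to $(p_W)_!(\omega_W\otimes-)$ for some $\omega_W\in\Sp^W$. If $W$ is a Poincar\'e complex, then $\omega_W$ is invertible \cite{KleinDualizing}. Moreover $\cK\mapsto(p_W)_!(\cK\otimes-)$ identifies $\Sp^W$ with the $\infty$-category $\Fun^L(\Sp^W,\Sp)$ of colimit-preserving functors. Hence, for a finite Poincar\'e complex $W$, we obtain an equivalence
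\begin{equation}\label{eq:Theta}
\Theta_W\colon\Sp^W\xrightarrow{\ \simeq\ }\Fun^L(\Sp^W,\Sp),\qquad\cK\mapsto(p_W)_*(\cK\otimes-).
\end{equation}
By its definition, $\Theta_W$ is natural for homotopy equivalences in $W$.

\section{The norm of the diagonal}\label{sec:primary}
In this section we prove Theorem \ref{thm:C}, which also introduces the use of the norm in a simple case.

Let $X$ be a Poincar\'e complex of dimension $d$. A Poincar\'e embedding of the diagonal gives a homotopy equivalence between $X\times X$ and a union $D(\xi)\cup_{S(\xi)}C$. Here $S(\xi)\to X$ is a $(d-1)$-spherical fibration with mapping cylinder $D(\xi)$, the inclusion of $X$ corresponds to the diagonal, and the Thom class of $\xi$ maps to the Poincar\'e dual of the diagonal. These are the only properties we use.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Swan \cite{Swan}, for $d\equiv3\pmod 4$ there is a finite $d$-dimensional Poincar\'e complex $X$ with fundamental group $\Sigma_3$ and universal cover $\tilde X\simeq S^d$. Put $W=\tilde X\times\tilde X$, and let $x,y\in H^d(W)$ be the classes coming from the two factors. Choose distinct transpositions $h,h'\in\Sigma_3$ and let $\iota=(h,h')$.

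By \ref{N1}, $\Nm_\iota(x)$ is pulled back from $H^{2d}(\tilde X/h)=0$, and likewise $\Nm_\iota(y)=0$. Thus \ref{N3} gives $\Nm_\iota(x+y)=\tr(xy)$. This class is nonzero, because the transfer maps onto the top cohomology group $H^{2d}(W/\iota)=\F_2$.

Suppose that the diagonal has a Poincar\'e embedding, and replace $W$ by the universal cover of $D(\xi)\cup C$. The preimage of $D(\xi)$ has six components $D_g$, corresponding to the graphs of the elements $g\in\Sigma_3$. The class $x+y$ is dual to the diagonal of $\tilde X$, so it has a representative supported in $D_1$. But $\iota D_1=D_{h'h}$ is disjoint from $D_1$. Hence $\Nm_\iota(x+y)=0$, a contradiction.
\end{proof}

\section{Two lens space bundles}\label{sec:manifolds}
In this section we define the manifolds of Theorem \ref{thm:A} and show that they are simple homotopy equivalent. We fix an odd integer $m\ge1$ and set $d=m+3$.

\begin{nota}
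Let $G=\langle t,h\mid t^{14}=h^2=1,\ hth=t^{-1}\rangle$. We call the elements outside $\langle t\rangle$ \emph{reflections}, and we write $z=t^7$ for the generator of the centre.
\end{nota}

\begin{defn}\label{defn:M}
Let $r=(r_1,r_2)$ be either $(1,1)$ or $(3,5)$. Let $S_r$ be the unit sphere of $\C^2$. For $s\in\R$ and $x=(x_1,x_2)\in S_r$ we set
\[
t^sx=\big(e^{2\pi ir_1s/14}x_1,\ e^{2\pi ir_2s/14}x_2\big),\qquad hx=(\bar x_1,\bar x_2).
\]
Then $ht^sh=t^{-s}$ for all real $s$, and integer values of $s$ give an action of $G$ on $S_r$. Let $G$ act on $T=S^m$ with $t$ acting trivially and $h$ antipodally. We define
\[
X_r=S_r\times T,\qquad M_r=X_r/G,\qquad L_r=S_r/\langle t\rangle.
\]
\end{defn}

The subgroup $\langle t\rangle$ acts freely on $S_r$, and the reflections act freely on $T$. All elements preserve the orientations of both spheres. So $M_r$ is a closed oriented $d$-manifold, and $M_r=(L_r\times T)/h$ is a bundle over $\RP^m$ with fibre $L_r$. The element $z$ acts on $S_r$ by $-1$.

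The fundamental group $\pi$ of $M_r$ does not depend on $r$. For $m\ge3$ it is $G$. For $m=1$ it is $\langle t,\tilde h\mid t^{14}=1,\ \tilde ht\tilde h^{-1}=t^{-1}\rangle$, and the kernel of $\pi\to G$ is $\langle\tilde h^2\rangle$.

\begin{prop}\label{prop:simple}
There is a simple homotopy equivalence $M_{(1,1)}\to M_{(3,5)}$.
\end{prop}
\begin{proof}
The map $S_{(1,1)}\to S_{(3,5)}$ sending $(x_1,x_2)$ to the normalisation of $(x_1^3,x_2^{19})$ is $G$-equivariant, since $19\equiv5\pmod{14}$. It has degree $57$. Choose a small disc in $S_{(1,1)}$ whose $28$ translates are pairwise disjoint. Change the map on this disc, relative to the boundary, by an element of degree $-2$ of $\pi_3(S^3)$, and make the corresponding change on each translate. As $G$ preserves orientations, we obtain a $G$-map $f_0$ of degree $57-2\cdot28=1$.

The map $f_0$ induces a homotopy equivalence $f_L\colon L_{(1,1)}\to L_{(3,5)}$. The map $f_0\times\mathrm{id}_T$ induces a homotopy equivalence $f\colon M_{(1,1)}\to M_{(3,5)}$ over $\RP^m$.

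Let $f_j$ be the restriction of $f$ over $\RP^j$. The preimage of $\RP^j$ in $M_r$ is obtained from that of $\RP^{j-1}$ by attaching $L_r\times D^j$ along $L_r\times S^{j-1}$, where $D^j\subset T$ is a hemisphere of $S^j$. On this piece $f$ is $f_L\times\mathrm{id}$. We push all Whitehead torsions forward to $\mathrm{Wh}(\pi)$. Since $T$ is connected, the inclusions of the fibres $L_r\times\set{x'}$ are all homotopic, so $f_L$ contributes one well-defined element $\tau_0\in\mathrm{Wh}(\pi)$. The sum and product formulas \cite[\S23]{Cohen} give
\[
\tau(f_j)=\tau(f_{j-1})+\big(1-\chi(S^{j-1})\big)\tau_0=\tau(f_{j-1})+(-1)^j\tau_0.
\]
Therefore $\tau(f)=\sum_{j=0}^m(-1)^j\tau_0$, which is zero because $m$ is odd.
\end{proof}

\section{Norms of Seifert classes}\label{sec:seifert}
In this section we describe the classes of degree $d-1$ in a finite cover of $\Conf_k(M_r)$, and we compute their norms for $k=2$. We drop the index $r$ where possible.

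\subsection{Classes of degree \texorpdfstring{$d-1$}{d-1}}
\begin{nota}
For $a<b$ and $g\in G$ let $\Delta^{ab}_g=\set{p\in X^k\mid p_b=gp_a}$. Let $\cC_k\subset X^k$ be the complement of all these diagonals. It is a regular cover of $\Conf_k(M)$ with group $G^k$. We use the normal subgroups
\[
K=\langle(z,\dots,z)\rangle,\qquad O=\langle t^2\rangle^k\cong(\Z/7)^k,
\]
and we put $Y_k=\cC_k/K$. The coordinate projections induce maps $\pr_{ab}\colon Y_k\to Y_2$.
\end{nota}

As $O$ has odd order, each $\F_2[O]$-module splits naturally as $V=V^O\oplus V^\circ$, where $V^\circ$ is the kernel of $\sum_{o\in O}o$. The functor $V\mapsto V^\circ$ is exact.

An element $\gamma\in G^k$ sends $\Delta^{ab}_g$ to the diagonal $\Delta^{ab}_{g'}$ with $g'=\gamma_bg\gamma_a^{-1}$. Accordingly, we let $G^k$ act on the summand $(a,b)$ of $\bigoplus_{a<b}\F_2[G]$ by $g\mapsto\gamma_bg\gamma_a^{-1}$.

\begin{lem}\label{lem:classes}
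For $K'=1$ and for $K'=K$, the coboundary map gives a $G^k$-equivariant isomorphism
\[
\partial\colon H^{d-1}(\cC_k/K')^\circ\xrightarrow{\ \cong\ }\bigoplus_{a<b}\F_2[G]^\circ.
\]
For $K'=K$, the summand $(a,b)$ corresponds to $\pr_{ab}^*H^{d-1}(Y_2)^\circ$.
\end{lem}
\begin{proof}
The $\Delta^{ab}_g/K'$ are closed connected submanifolds of codimension $d$ in $X^k/K'$, and any two of them meet in codimension at least $2d$. So their Thom classes form a basis of $H^d(X^k/K',\cC_k/K')$. These classes are pulled back from the case $k=2$ along the coordinate projections.

The action of $O$ on $X^k/K'$ extends to the connected group of transformations $(t^{s_1},\dots,t^{s_k})$ with $s_a\in\R$. Hence $H^*(X^k/K')^\circ=0$. Now apply $(-)^\circ$ to the long exact sequence of the pair.
\end{proof}

For the rest of the section let $k=2$, $Y=Y_2$ and $\Delta_g=\Delta^{12}_g$. We write $H^{d-1}(Y)^\circ=E^+\oplus E^-$, where $E^+$ corresponds to $\F_2[\langle t\rangle]^\circ$ and $E^-$ to $\F_2[\langle t\rangle h]^\circ$. The deck transformation $(h,1)$ exchanges $E^+$ and $E^-$.

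\subsection{Seifert classes}
We write points of $X\times X$ as $((x,x'),(y,y'))$, with $x,y\in S$ and $x',y'\in T$.

\begin{nota}
Let $W_0=(S\times S)/\pm1$, let $D_0\subset W_0$ be the union of the fourteen graphs $\set{y=t^jx}$, and let $Y_0=W_0\setminus D_0$. The equation $x'=y'$ defines a properly embedded submanifold
\[
i\colon Y_0\times T\to Y
\]
of codimension $m$. Indeed, the diagonals $\Delta_g$ with $g$ a reflection lie in $\set{y'=-x'}$.
\end{nota}

\begin{defn}
For $j\in\Z/14$ let $\bar A_j\subset W_0$ be the image of
\[
\set{(x,t^sx)\mid x\in S,\ j\le s\le j+1},
\]
and let $A_j=\bar A_j\cap Y_0$. We denote by $a_j\in H^2(Y_0)$ the class dual to $A_j$, and we call $\nu_j=i_!(a_j\times1)\in H^{d-1}(Y)$ a \emph{Seifert class}.
\end{defn}

The equation $t^cx=x$ has no solution with $0<|c|\le1$. So $\bar A_j$ is an embedded copy of $\RP^3\times[0,1]$ with boundary in $D_0$, and $A_j$ is a properly embedded submanifold of $Y_0$. We have $\partial\nu_j=t^j+t^{j+1}\in\F_2[G]$.

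\begin{lem}\label{lem:span}
The space $E^+$ lies in the span of the classes $\nu_j$. The class $\nu_0+\nu_2$ belongs to $E^+$, and its stabiliser in $O$ has index $7$.
\end{lem}
\begin{proof}
The element $(t^{2u},t^{2v})\in O$ sends $A_j$ to $A_{j+2v-2u}$, so the span $V$ of the $\nu_j$ is $O$-invariant. The map $\partial$ sends $V$ onto the augmentation ideal of $\F_2[\langle t\rangle]$, hence $V^\circ$ onto $\F_2[\langle t\rangle]^\circ$. Lemma \ref{lem:classes} gives $V^\circ=E^+$. The second claim follows from the description of the action.
\end{proof}

\begin{lem}\label{lem:square}
We have $a_j^2=0$ for all $j$.
\end{lem}
\begin{proof}
Both $W_0\cong SO(4)$ and $\bar A_j\cong\RP^3\times[0,1]$ are parallelisable. So the normal bundle of $A_j$ is stably trivial, and its class $w_2$ vanishes.
\end{proof}

\subsection{Reduction to the fibre}
Let $\iota=(t^uh,t^vh)\in G^2$ be a pair of reflections. It acts as a free involution on $Y$. It preserves $Y_0\times T$, acting antipodally on $T$ and by an involution $\iota_0$ on $Y_0$. On the points $(x,t^sx)$ it changes the parameter by
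\begin{equation}\label{eq:iota}
s\mapsto v-u-s.
\end{equation}
In particular $\iota_0$ permutes the submanifolds $A_j$.

Choose $x'\in T$ and consider the proper embedding $Y_0\cong Y_0\times\set{x'}\to Y/\iota$. We denote its Gysin map by
\[
\lambda\colon H^4(Y_0)\to H^{2d-2}(Y/\iota).
\]
Since $T$ is connected, $\lambda$ does not depend on $x'$. Comparing $x'$ with $-x'$ shows that $\lambda\circ\iota_0^*=\lambda$.

\begin{prop}\label{prop:fibre}
For all $a\in H^2(Y_0)$ we have $\Nm_\iota\big(i_!(a\times1)\big)=\lambda(a\cdot\iota_0^*a)$.
\end{prop}
\begin{proof}
Let $q\colon(Y_0\times T)/\iota\to\RP^m$ be the projection. The class $w$ is the pullback of the generator of $H^1(\RP^m)$. The normal bundle $\xi$ of $(Y_0\times T)/\iota$ in $Y/\iota$ is $q^*T\RP^m$, so its total Stiefel--Whitney class is $(1+w)^{m+1}$. Therefore
\[
\sum_{l=0}^mw^{m-l}w_l(\xi)=\sum_{l=0}^m\binom{m+1}{l}w^m=(2^{m+1}-1)w^m=w^m.
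\]
The class $w^m$ is dual to a fibre $\kappa\colon Y_0\to(Y_0\times T)/\iota$ of $q$. The map $\kappa$ factors through $\varrho$, so \ref{N2} gives
\[
\Nm_\iota(a\times1)\cdot w^m=\kappa_!\kappa^*\Nm_\iota(a\times1)=\kappa_!(a\cdot\iota_0^*a).
\]
We conclude by Lemma \ref{lem:gysin}.
\end{proof}

\subsection{The two computations}
\begin{prop}\label{prop:vanish}
Let $r=(1,1)$. Then $\Nm_\iota(\nu)=0$ for every pair of reflections $\iota$ and every $\nu\in E^+\cup E^-$.
\end{prop}
\begin{proof}
Conjugation by $(h,1)$ preserves the set of pairs of reflections, so by \ref{N1} it suffices to treat $E^+$. For $r=(1,1)$, the equation $t^cx=x$ forces $c\in14\Z$. So the $A_j$ are pairwise disjoint. Together with Lemma \ref{lem:square}, this shows that all products vanish on the span of the $a_j$. This span is invariant under $\iota_0^*$. Now apply Lemma \ref{lem:span} and Proposition \ref{prop:fibre}.
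\end{proof}

\begin{prop}\label{prop:nonvanish}
Let $r=(3,5)$ and $\iota=(h,th)$. Then $\Nm_\iota(\nu_0+\nu_2)\ne0$.
\end{prop}
\begin{proof}
By \eqref{eq:iota} we have $\iota_0A_j=A_{-j}$. Proposition \ref{prop:fibre} gives
\[
\Nm_\iota(\nu_0+\nu_2)=\lambda\big(a_0^2+a_0a_{-2}+a_0a_2+a_2a_{-2}\big)=\lambda(a_2a_{-2}).
\]
The second equality holds because $a_0^2=0$, $a_0a_{-2}=\iota_0^*(a_0a_2)$ and $\lambda\iota_0^*=\lambda$.

We first determine $A_2\cap A_{-2}$. Its points are the pairs $(x,t^sx)=(x,t^{s'}x)$ in $Y_0$ with $2<s<3$ and $-2<s'<-1$. Then $c=s-s'$ lies in $(3,5)$ and $t^cx=x$. In this interval $5c$ is never a multiple of $14$, and $3c$ is one only for $c=14/3$. Hence $x=(x_1,0)$ and $8/3<s<3$. For such $x$ and $s$ the point $(x,t^sx)$ does not lie in $D_0$, because $3s\notin\Z$. Thus $A_2\cap A_{-2}$ is the interior of the annulus
\[
B=\set{(x,t^sx)\mid x=(x_1,0),\ 8/3\le s\le3}/\pm1.
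\]
One boundary circle of $B$ lies on the graph of $t^3$. The other lies on the graph of $t^{-2}$, since $t^{8/3}x=t^{-2}x$ for these $x$.

The intersection is transverse. Indeed, at a point $(x,y)$ of it, the sum of the two tangent spaces surjects onto $T_xS$. It also contains all vectors $(0,\eta)$ with $\eta\in(t^s-t^{s'})T_xS$ or with $\eta$ tangent to the orbit $\set{t^cy\mid c\in\R}$. The former span $0\oplus\C$ and the latter span the tangent line to $S^1\times0$, so together they span $T_yS$. Therefore $a_2a_{-2}$ corresponds to $[B]\in H_2(W_0,D_0)$.

Now put $W=(X\times X)/K$ and $D=\bigcup_g\Delta_g/K$, so that $Y=W\setminus D$. We regard $B$ as a surface in $W$ by fixing $x'=y'$. Then $\lambda(a_2a_{-2})$ corresponds to $\varrho_*[B]\in H_2(W/\iota,D/\iota)$. We detect this class with a product of two classes of degree one.

The involution $\iota$ sends $\Delta_{t^j}$ to $\Delta_{t^{1-j}}$ and $\Delta_{t^jh}$ to $\Delta_{t^{1-j}h}$. So it permutes the components of $D$ freely, and we can choose $\epsilon\in H^0(D)$ with $\iota^*\epsilon=\epsilon+1$. This trivialises the double cover $\varrho\colon W\to W/\iota$ over $D/\iota$. We obtain a relative class $\bar w\in H^1(W/\iota,D/\iota)$ such that $\varrho^*\bar w$ is the coboundary of $\epsilon$.

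The cover $X\times X\to W/\iota$ has group $K\times\langle\iota\rangle$. Let $\zeta\in H^1(W/\iota)$ be given by the projection to $K$. The class $\varrho^*\zeta$ is nonzero on each boundary circle of $B$, since that circle lifts to a path from $x$ to $-x$. Hence
\[
\langle\bar w\zeta,\varrho_*[B]\rangle=\langle\epsilon\cdot\varrho^*\zeta,[\partial B]\rangle=\epsilon(\Delta_{t^3})+\epsilon(\Delta_{t^{-2}})=1,
\]
where the last equality uses $\iota\Delta_{t^3}=\Delta_{t^{-2}}$.
\end{proof}

\section{Distinguishing the configuration spaces}\label{sec:distinguish}
In this section we prove Theorem \ref{thm:A}. A homotopy equivalence of configuration spaces may induce any automorphism of the fundamental group, so we must describe the invariant intrinsically. We fix $k\ge2$.

\subsection{Characteristic covers}
Since $d\ge3$, the fundamental groups of $\Conf_k(M_r)$ and $\UConf_k(M_r)$ are $\pi^k$ and $\pi\wr\Sigma_k$.

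\begin{lem}\label{lem:char}
The subgroup $\pi^k$ is characteristic in $\pi\wr\Sigma_k$, and the kernel of $\pi^k\to G^k$ is characteristic in $\pi^k$.
\end{lem}
\begin{proof}
The subgroup $\langle t^2\rangle^k$ is the largest normal $7$-subgroup of $\pi\wr\Sigma_k$. Its centraliser is $\langle t\rangle^k$ for $m\ge3$, and $(\langle t\rangle\times\langle\tilde h^2\rangle)^k$ for $m=1$. In both cases the elements of order at most two in the centraliser form $\langle z\rangle^k$. The centraliser of $\langle z\rangle^k$ is $\pi^k$, which proves the first claim.

For $m\ge3$ the second claim is empty. For $m=1$ the squares in $\pi$ are the elements $t^{2j}\tilde h^{4l}$ and $\tilde h^{4l+2}$. So the kernel $\langle\tilde h^2\rangle^k$ is the set of central elements of $\pi^k$ that are squares.
\end{proof}

It follows that a homotopy equivalence between the ordered, or between the unordered, configuration spaces of $M_{(1,1)}$ and $M_{(3,5)}$ lifts to a homotopy equivalence between the two spaces $\cC_k$. This lift is equivariant with respect to some automorphism $\alpha$ of $G^k$.

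\begin{lem}\label{lem:alpha}
Such an automorphism $\alpha$ preserves $O$, $K$ and the set of $k$-tuples of reflections.
\end{lem}
\begin{proof}
The subgroup $O$ is the unique Sylow $7$-subgroup. The $k$-tuples of reflections are the elements whose conjugation action inverts $O$. A central element $(z^{e_1},\dots,z^{e_k})$ acts on the summand $(a,b)$ in Lemma \ref{lem:classes} as multiplication by $z^{e_b-e_a}$, and $z$ acts nontrivially on $\F_2[G]^\circ$. So $K$ is the group of central elements acting trivially on $H^{d-1}(\cC_k)^\circ$. This description is preserved by the lift.
\end{proof}

\subsection{The invariant}
\begin{defn}
We say that $\cC_k$ has \emph{nontrivial norms} if there are a $k$-tuple of reflections $\iota\in G^k$ and a class $\nu\in H^{d-1}(Y_k)^\circ$ such that the stabiliser of $\nu$ in $O$ has index $7$ and $\Nm_\iota(\nu)\ne0$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:A}]
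Let $M=M_{(1,1)}$ and $M'=M_{(3,5)}$, which are simple homotopy equivalent by Proposition \ref{prop:simple}. By Lemmas \ref{lem:char} and \ref{lem:alpha} and by \ref{N1}, it suffices to show that $\cC_k$ has nontrivial norms for $M'$ but not for $M$.

Consider first $M$. By Lemma \ref{lem:classes},
\[
H^{d-1}(Y_k)^\circ=\bigoplus_{a<b}\big(\pr_{ab}^*E^+\oplus\pr_{ab}^*E^-\big).
\]
The group $O$ acts on $\pr_{ab}^*E^+$ through $o\mapsto o_bo_a^{-1}$, and on $\pr_{ab}^*E^-$ through $o\mapsto o_bo_a$. The stabiliser of a nonzero vector of a summand is exactly the kernel of the corresponding homomorphism $O\to\Z/7$. These kernels are pairwise distinct. So a class whose stabiliser has index $7$ has the form $\pr_{ab}^*\nu'$ with $\nu'\in E^+\cup E^-$. For any tuple of reflections $\iota$, its norm is the pullback of $\Nm_{(\iota_a,\iota_b)}(\nu')$, which vanishes by Proposition \ref{prop:vanish}.

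Now consider $M'$. Its Euler characteristic is zero, so after choosing a metric it has a unit vector field $\eta$. Let $\delta>0$ be smaller than the injectivity radius. We define a section of $\Conf_k(M')\to\Conf_2(M')$ by setting
\[
p_c=\exp_{p_1}\big(c^{-1}\min(\delta,\mathrm{dist}(p_1,p_2))\,\eta(p_1)\big),\qquad 3\le c\le k.
\]
The same formula in $X$ lifts it to a map $\cC_2\to\cC_k$, which is equivariant with respect to $(\gamma_1,\gamma_2)\mapsto(\gamma_1,\gamma_2,\gamma_1,\dots,\gamma_1)$. We obtain a section $\sigma\colon Y_2\to Y_k$ of $\pr_{12}$ that intertwines $(h,th)$ with $\iota=(h,th,h,\dots,h)$.

Let $\nu=\pr_{12}^*(\nu_0+\nu_2)$. By Lemma \ref{lem:span}, $\nu$ lies in $H^{d-1}(Y_k)^\circ$ and its stabiliser has index $7$. The pullback of $\Nm_\iota(\nu)$ along $\sigma$ is $\Nm_{(h,th)}(\nu_0+\nu_2)$, which is nonzero by Proposition \ref{prop:nonvanish}.
\end{proof}

\section{Two points in a simply connected manifold}\label{sec:simplyconnected}
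In this final section we prove Theorem \ref{thm:B}. We write $W=M\times M$ and $C=\Conf_2(M)$, with inclusion $j\colon C\to W$. We use primes for the same objects associated with $M'$, and we put $F=f\times f\colon W'\to W$. The group $C_2$ acts everywhere by the flip $\tau$.

\subsection{An equivariant stable lift}
For a finite Poincar\'e complex $X$, consider the colimit-preserving functor
\[
\Gamma_X^{\mathrm{rel}}=\fib\big((p_{X\times X})_*\to(p_X)_*\Delta^*\big)\colon\Sp^{X\times X}\to\Sp
\]
of sections vanishing on the diagonal.

\begin{defn}
We let $\epsilon_X\colon\cJ_X\to\bS$ be the morphism in $\Sp^{X\times X}$ corresponding to $\Gamma^{\mathrm{rel}}_X\to(p_{X\times X})_*$ under the equivalence $\Theta_{X\times X}$ of \eqref{eq:Theta}.
\end{defn}

The cofibre map of $\epsilon_X$ is the class of the diagonal. The definition uses only the arrow $\Delta\colon X\to X\times X$, and it is natural for equivalences of such arrows. This arrow carries a $C_2$-action, naturally in $X$. So $\epsilon_X$ is $C_2$-equivariant, meaning that it descends to $(X\times X)_{hC_2}$, and $f$ induces an equivariant equivalence
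\begin{equation}\label{eq:invariance}
\epsilon_{M'}\simeq F^*\epsilon_M.
\end{equation}

\begin{lem}\label{lem:complement}
For a closed smooth manifold $M$, the morphism $\epsilon_M$ is equivariantly equivalent, over $\bS$, to the counit $j_!\bS\to\bS$.
\end{lem}
\begin{proof}
For $\cL\in\Sp^W$ and $U\subseteq W$ open, let $\Gamma_c(U;\cL)$ denote the spectrum of compactly supported sections. By Verdier duality \cite[\S5.5.5]{HA}, this is a cosheaf in $U$. It is locally constant, with costalk $\omega_x\otimes\cL_x$, where $\omega_x$ is the value of $\Gamma_c(-;\bS)$ on a small disc around $x$. This gives the Poincar\'e duality equivalence
\[
\Gamma_c(U;\cL)\simeq(p_U)_!\big((\omega\otimes\cL)|_U\big).
\]
It is natural in $U$, in $\cL$, and for diffeomorphisms of $W$, in particular for the flip.

The existence of tubular neighbourhoods gives $\Gamma_c(C;\cL)\simeq\Gamma_M^{\mathrm{rel}}(\cL)$. The projection formula, followed by the above equivalence for $U=W$, gives
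\[
(p_C)_!j^*(\omega\otimes\cL)\simeq(p_W)_!(\omega\otimes j_!\bS\otimes\cL)\simeq\Theta_W(j_!\bS)(\cL).
\]
By naturality in $U$, the map $\Gamma_c(C;\cL)\to\Gamma_c(W;\cL)$ corresponds to the counit. The claim follows because $\Theta_W$ is an equivalence.
\end{proof}

\begin{nota}
Let $B=\UConf_2(M')\simeq C'_{hC_2}$. Let $E\to B$ be the homotopy pullback of $C_{hC_2}\to W_{hC_2}$ along the map $B\to W_{hC_2}$ induced by $Fj'$. Its fibre $\Phi$ is the homotopy fibre of $j$.
\end{nota}

A section of the pullback of $E$ to $C'$ is the same as a lift of $Fj'$ along $j$, up to homotopy.

\begin{prop}\label{prop:stable}
The augmentation $\Sigma^\infty_BE_+\to\bS$ in $\Sp^B$ has a section.
\end{prop}
\begin{proof}
By the Beck--Chevalley equivalence and Lemma \ref{lem:complement}, the augmentation is the pullback to $B$ of $\epsilon_M$. By \eqref{eq:invariance} and Lemma \ref{lem:complement} again, it is equivalent to the pullback to $B$ of the counit $j'_!\bS\to\bS$, all maps being taken on homotopy orbits. The unit $\bS\to(j')^*j'_!\bS$ is a section of this pullback.
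\end{proof}

\subsection{The unstable obstruction}
We now assume that $M$ is simply connected and $d\ge3$. Then $C$ and $C'$ are simply connected as well.

\begin{lem}\label{lem:top}
Let $A$ be a local system of abelian groups on $B$.
\begin{enumerate}
\item $H^i(C';A)=0$ for $i>2d-2$, and $H^{2d-2}(C';A)\cong H_2(M';A)$.
\item If $2\cdot H_2(M';A)=0$ and the deck transformation acts on the stalk of $A$ by $\pm1$, then $H^{2d-2}(B;A)\to H^{2d-2}(C';A)$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
The pullback of $A$ to $C'$ is constant, and duality gives $H^i(C';A)\cong H_{2d-i}(W',\Delta;A)$. Since $M'$ is simply connected, the latter group vanishes for $2d-i<2$. For $2d-i=2$ it is the quotient of $H_2(M';A)^{\oplus2}$ by the diagonal subgroup. This proves (1), and shows that the flip acts on $H^{2d-2}(C';A)$ by a sign.

Let $c$ be the largest degree in which the manifold $B$ has nonzero cohomology for some local system. Let $\varrho\colon C'\to B$ be the double cover. The trace map $\varrho_*\varrho^*A'\to A'$ is surjective for every local system $A'$, so the transfer $H^i(C';A')\to H^i(B;A')$ is surjective for $i\ge c$. By (1) this forces $c\le2d-2$. Hence every class in $H^{2d-2}(B;A)$ has the form $\tr(y)$. Its pullback to $C'$ is $y\pm y$, which vanishes under the hypothesis of (2).
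\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $n=d-1$. The pair $(W,C)$ is $(d-1)$-connected, and $\pi_d(W,C)\cong H_d(W,C;\Z)\cong\Z$. So $\Phi$ is $(n-1)$-connected with $H_n(\Phi;\Z)\cong\Z$.

Let $E^{\mathrm{st}}\to B$ be the fibration whose fibre is the homotopy fibre over $1$ of $\Omega^\infty\Sigma^\infty\Phi_+\to\Omega^\infty\bS$. There is a natural map $E\to E^{\mathrm{st}}$ over $B$. After choosing a base point, it is the stabilisation map $\Phi\to Q\Phi$ on each fibre. By the Snaith splitting \cite{Snaith} and the Hurewicz theorem, the pair $(Q\Phi,\Phi)$ is $(2n-1)$-connected and
\[
\pi_{2n}(Q\Phi,\Phi)\cong H_{2n}\big((\Phi\wedge\Phi)_{hC_2};\Z\big)\cong
\begin{cases}\Z/2&\text{if $d$ is even,}\\ \Z&\text{if $d$ is odd.}\end{cases}
\]

Proposition \ref{prop:stable} provides a section of $E^{\mathrm{st}}\to B$. The first obstruction to lifting it to $E$ is a class $o\in H^{2d-2}(B;A)$, where $A$ is a local system with the above group as its stalk. Our hypothesis on $d$ and $H_2(M;\Z)$ says that $2\cdot H_2(M';A)=0$. So the pullback of $o$ to $C'$ vanishes, by Lemma \ref{lem:top}(2). Over $C'$ all further obstructions lie in zero groups, by Lemma \ref{lem:top}(1). We obtain a map $g\colon C'\to C$ with $jg\simeq Fj'$.

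It remains to show that $g$ is a homotopy equivalence. Take homology with coefficients in any field. The map
\[
H_i(W)\to H_i(W,C)\cong H_{i-d}(M)
\]
is intersection with the diagonal. It is surjective, as it sends $[M]\times a$ to $\pm a$. So $j_*$ is injective and $\dim H_i(C)=\dim H_i(W)-\dim H_{i-d}(M)$. The same holds for $M'$, so $C$ and $C'$ have the same Betti numbers. Since $j_*g_*=F_*j'_*$ is injective, $g_*$ is an isomorphism. As this holds over every field, $g$ is an integral homology equivalence of simply connected spaces, hence a homotopy equivalence.
\end{proof}

\begin{rem}
For arbitrary odd $d$, the same argument leaves a single obstruction, lying in $2\cdot H_2(M;\Z)$. We have not been able to show that it vanishes. Also, the map $g$ need not be equivariant: we have only shown that $o$ dies on $C'$. So Theorem \ref{thm:B} makes no claim about $\UConf_2$.
\end{rem}

\end{document}
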